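\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Bif}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Growth of trace sets]{On the growth of the trace set of a group with a transcendental trace}
\author{Claude}
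\date{Autonomous unpublished manuscript}

\begin{abstract}
For a hyperbolic surface of finite area whose Fuchsian group has at least one transcendental trace, we show that the closed geodesics of length at most $L$ have $e^{(1+o(1))L}$ distinct lengths. Exponential mean multiplicity therefore forces all traces to be algebraic, and can occur for only countably many surfaces. Applications to Kleinian groups, to word growth, and to braids are given.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G\backslash\mathbb{H}^2$ be a hyperbolic surface or orbifold of finite area, where $G\subset\PSL_2(\R)$. Write $N_X(L)$ for the number of closed geodesics on $X$ of length at most $L$, and $D_X(L)$ for the number of distinct lengths among them. The prime geodesic theorem gives $N_X(L)=e^{(1+o(1))L}$. The growth of $D_X(L)$, or equivalently that of the \emph{mean multiplicity} $N_X(L)/D_X(L)$, depends on the arithmetic of $X$. Determining it is an old problem (see Section \ref{history}).

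Our main result determines the exponential rate for all but countably many surfaces.

\begin{theorem}\label{main}
If some element of $G$ has transcendental trace, then
\[
\lim_{L\to\infty}\frac{1}{L}\log D_X(L)=1.
\]
Equivalently, the set $\{|\tr g| : g\in G\}$ has $T^{2+o(1)}$ elements in the interval $[0,T]$.
\end{theorem}

Some hypothesis is needed, since the trace set of an arithmetic surface has only $O(T)$ elements in $[0,T]$ \cite{LS}. Our hypothesis is far weaker than genericity. For example, all the Fenchel--Nielsen coordinates but one may be those of an arithmetic surface.

Sarnak \cite{Sarnak} conjectured that $X$ is arithmetic if its trace set has boundedly many points in each unit interval (the \emph{bounded clustering property}). Schmutz \cite{Schmutz} conjectured that linear growth of the trace set is already enough. Theorem \ref{main} settles the transcendental case of both conjectures, with the best possible exponent.

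\begin{corollary}\label{algebraic}
Suppose that $\limsup_L\frac1L\log\big(N_X(L)/D_X(L)\big)>0$. This holds, in particular, if the trace set has linear growth or bounded clustering. Then all traces of $G$ are algebraic. Up to isometry there are only countably many such $X$.
\end{corollary}

The closest earlier result that we know is due to Hao \cite{Hao}: in each genus at least $3$, and for each $\epsilon>0$, the closed surfaces whose trace set grows faster than $T^{2-\epsilon}$ form a set of positive Weil--Petersson volume. We prove nothing about surfaces all of whose traces are algebraic, so we do not settle the two conjectures in full.

\subsection{A general form of the theorem, and its applications}\label{general}
Discreteness plays no role in the general statement. Let $\Gamma\subset\SL_2(\C)$ be a group. A \emph{length function} on $\Gamma$ is a map $|\cdot|:\Gamma\to[0,\infty)$ such that $|gh|\le|g|+|h|$ and all balls $B(R)=\{g:|g|\le R\}$ are finite. For a nonempty finite set $\Sigma\subset\Gamma$, let $\Sigma^n$ be the set of products of $n$ elements of $\Sigma$, and put
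\[
h(\Sigma)=\lim_{n\to\infty}\frac1n\log\#\Sigma^n .
\]

\begin{theorem}\label{technical}
Let $\Gamma\subset\SL_2(\C)$ be finitely generated and not virtually solvable, and suppose that some element of $\Gamma$ has transcendental trace. Then for every length function, every $\ell>0$, and every nonempty $\Sigma\subset B(\ell)$,
\[
\liminf_{R\to\infty}\frac1R\log\#\tr B(R)\ \ge\ \frac{h(\Sigma)}{\ell}.
\]
\end{theorem}

Our first application contains the lower bound in Theorem \ref{main}.

\begin{theorem}\label{kleinian}
Let $G\subset\PSL_2(\C)$ be a finitely generated non-elementary discrete group with critical exponent $\delta$, and suppose that some element of $G$ has transcendental trace. Then the loxodromic elements of $G$ of translation length at most $L$ have at least $e^{(\delta-o(1))L}$ distinct complex lengths.
\end{theorem}

Breuillard, Cornulier, Lubotzky and Meiri \cite{BCLM} proved that, in a finitely generated linear group which is not virtually solvable, the number of characteristic polynomials in a ball grows exponentially. Our second application identifies the rate for the groups of Theorem \ref{technical}.

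\begin{theorem}\label{word}
Let $\Gamma$ be as in Theorem \ref{technical}, with the word metric of any finite generating set. Then
\[
\lim_{n\to\infty}\frac1n\log\#\tr B(n)=\lim_{n\to\infty}\frac1n\log\#B(n).
\]
In particular, the conjugacy growth and the word growth of $\Gamma$ have the same exponential rate.
\end{theorem}

A third application, Proposition \ref{braids}, counts the Jones polynomials of closed $3$-braids.

\subsection{Outline of the proof of Theorem \ref{technical}}
We regard the transcendental trace as a variable. Then $\Gamma$ becomes a group of matrices of regular functions on an affine curve $Z$, and elements with equal traces have equal trace functions (Section \ref{curve}). We shall recover a long word from the \emph{zeros} of its trace function.

In Section \ref{schottky} we replace $\Sigma^n$ by a Schottky set $S$ of almost the same size. It is Schottky on discs of $Z$ which meet the bifurcation set of $\Gamma$. Products of elements of $S$ are loxodromic on these discs, so their traces have no zeros there.

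Because the discs meet the bifurcation set, $\Gamma$ contains special elements which we call markers (Section \ref{markers}). Inserting a marker into a word creates a zero of the trace in a small disc belonging to that marker. The position of this zero, together with the letters before the marker, determines a long block of letters after it. We use a fixed number of markers to cut a word into blocks, and decode the blocks one at a time (Section \ref{decoding}).

\section{Contracting matrices}\label{contracting}

Here we collect the linear algebra that is used later. Until Section \ref{applications}, $\Gamma$ is a group as in Theorem \ref{technical}. Since $\Gamma$ is not virtually solvable, its image under any faithful representation in $\SL_2$ over a field of characteristic zero is Zariski dense.

\subsection{Coordinates}
Let $k$ be a field with an absolute value. The norm $\|\cdot\|$ of a matrix, a vector or a linear form is the largest absolute value of its coefficients. For $s\in\SL_2(k)$ with $s_{11}\neq0$, put
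\[
p(s)=s_{21}/s_{11},\qquad q(s)=s_{12}/s_{11},\qquad r(s)=s_{11}^{-2}.
\]
We identify $x\in k$ with the line through $\hat x=(1,x)^T$. Then
\begin{equation}\label{form}
s=s_{11}\begin{pmatrix}1&q\\ p&pq+r\end{pmatrix},\qquad
s\hat x=s_{11}(1+qx)\,\widehat{s(x)},\qquad
s(x)=p+\frac{rx}{1+qx}.
\end{equation}
Thus $p$ and $r$ are the value and the derivative of the M\"obius map $s$ at $0$. Transposition exchanges $p$ and $q$. If $a=\operatorname{diag}(\alpha,\alpha^{-1})$, then
\begin{equation}\label{scaling}
p(a^msa^m)=\alpha^{-2m}p(s),\qquad q(a^msa^m)=\alpha^{-2m}q(s),\qquad r(a^msa^m)=\alpha^{-4m}r(s).
\end{equation}

\begin{definition}
A matrix $s$ is \emph{contracting} if $s_{11}\neq0$ and $|p(s)|$, $|q(s)|$, $|r(s)|$ are all less than $1/10$. Two contracting matrices $s,s'$ are \emph{separated} if
\[
|p(s)-p(s')|>10\big(|r(s)|+|r(s')|\big).
\]
\end{definition}

\begin{lemma}\label{estimates}
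Let $k=\C$, let $\D$ be the closed unit disc, and let $x,x'\in\D$.
\begin{enumerate}
\item If $s$ is contracting, then $|s(x)|\le\frac12$ and
\[
\tfrac12|r(s)|\,|x-x'|\le|s(x)-s(x')|\le\tfrac12|x-x'|.
\]
\item If $s,s'$ are separated, then $|s(x)-s'(x')|\ge|r(s)|$.
\item Let $Y=s_1\cdots s_n$ be a product of contracting matrices, and put $x_i=s_{i+1}\cdots s_n(0)$. Then
\[
Y_{11}=\prod_{i=1}^n(s_i)_{11}\big(1+q(s_i)x_i\big)\neq0,
\]
and $p(Y)=s_1\cdots s_n(0)$, \ $q(Y)=s_n^T\cdots s_1^T(0)$, \ $|r(Y)|\le2^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|1+qx|\in[0.9,1.1]$. By \eqref{form}, $|s(x)-p|\le2|r|$ and
\[
s(x)-s(x')=\frac{r(x-x')}{(1+qx)(1+qx')}.
\]
This gives (1) and (2). Part (3) follows from \eqref{form} and the chain rule.
\end{proof}

\subsection{Elements in general position}
The next lemma serves the same purpose as the finite sets used by Abels, Margulis and Soifer \cite{AMS} to make elements proximal.

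\begin{lemma}\label{position}
Let $\Gamma\subset\SL_2(k)$ be Zariski dense. There are arbitrarily large finite sets $F\subset\Gamma$ in which any four elements are linearly independent. Given such an $F$ and a valued extension field $k'$ of $k$, there is $c>0$ such that every linear form $\lambda$ on $M_2(k')$ satisfies $|\lambda(f)|\ge c\|\lambda\|$ for all but at most three $f\in F$.
\end{lemma}

\begin{proof}
The variety $\SL_2$ is irreducible and lies in no hyperplane. So $\Gamma$ is not covered by finitely many proper subspaces, and $F$ can be chosen one element at a time. For the second assertion, express the matrix units in each of the finitely many bases contained in $F$.
\end{proof}

\section{The parameter curve and its bifurcation set}\label{curve}

In this section we place $\Gamma$ in a one-parameter algebraic family, and prove the dichotomy (Proposition \ref{dichotomy}) on which Section \ref{schottky} rests.

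\subsection{The curve}
Fix $g_0\in\Gamma$ with transcendental trace $\tau$. The entries of $\Gamma$ generate a finitely generated field $k_0$. Extend $\tau$ to a transcendence basis $\tau,t_2,\dots,t_d$ of $k_0$. The assignment $\tau\mapsto t$, $t_i\mapsto t_i\in\C$ extends to an embedding of $k_0$ in a finite extension $K$ of $\C(t)$.

Let $\overline Z$ be the smooth projective curve with function field $K$. Then $\Gamma\subset\SL_2(K)$, and $\tau$ is a nonconstant function on $\overline Z$. Two elements of $\Gamma$ have the same trace in $\C$ if and only if they have the same trace in $K$.

Let $E\subset\overline Z$ be the set of points at which some trace has a pole. It is nonempty, and it is finite because $\Gamma$ is finitely generated. Put $Z=\overline Z\setminus E$, and let $\OO$ be the coordinate ring of this affine curve.

\begin{lemma}
The group $\Gamma$ is conjugate in $\operatorname{GL}_2(K)$ to a subgroup of $\SL_2(\OO)$.
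\end{lemma}

\begin{proof}
Choose a basis $\gamma_1,\dots,\gamma_4\in\Gamma$ of $M_2(K)$, with dual basis $\gamma_i^*$ for the trace form. Every $g=\sum\tr(g\gamma_i)\gamma_i^*$ in $\Gamma$ lies in $\sum\OO\gamma_i^*$. Hence the $\Gamma$-stable module $\Lambda=\sum_g g\,\OO^2$ is finitely generated, and so is isomorphic to $\OO\oplus I$ for an ideal $I$. The class group of $\OO$ is a quotient of the Jacobian of $\overline Z$, and is therefore divisible. If $I'$ is a fractional ideal with $I'^2I$ principal, then $I'\Lambda$ is a free $\Gamma$-stable lattice.
\end{proof}

From now on $\Gamma\subset\SL_2(\OO)$. For $z\in Z$, let $\rho_z:\Gamma\to\SL_2(\C)$ be the evaluation map $g\mapsto g(z)$.

\subsection{The bifurcation set}

\begin{definition}
Let $\Bif\subset Z$ be the closure of the set of $z$ such that $\tr g(z)\in[-2,2]$ for some $g\in\Gamma$ with nonconstant trace.
\end{definition}

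The set $\Bif$ is nonempty, since $\tau$ omits only finitely many values on $Z$. The following is a form of Sullivan's stability theorem \cite{Sullivan} (see also \cite{DD}). We include a proof in our setting.

\begin{proposition}\label{dichotomy}
Either $\Bif=Z$, or there is $y\in\Bif$ such that $\rho_y$ is injective with discrete image.
\end{proposition}

\begin{proof}
Suppose that $\Omega=Z\setminus\Bif$ is nonempty, and let $z\in\Omega$.

First we show that $\rho_z$ is injective. If $g\neq\pm1$, then by Zariski density there is $\gamma\in\Gamma$ with $\tr[g,\gamma]\neq2$ in $K$. Whether or not this function is constant, it omits the value $2$ on $\Omega$. So $g(z)\neq\pm1$. Also $\rho_z(-1)=-1$ if $-1\in\Gamma$.

Next suppose that $\tau(z)^2\notin\R$. We claim that $\rho_z(\Gamma)$ is discrete. If not, the Lie algebra $\mathfrak g$ of its closure is nonzero. The complex subspaces $\mathfrak g+i\mathfrak g$ and $\mathfrak g\cap i\mathfrak g$ are invariant under a Zariski dense group, so $\mathfrak g$ is $\mathfrak{sl}_2(\C)$ or a real form of it. It is not a real form, because the adjoint trace $\tau(z)^2-1$ of $g_0(z)$ is not real. Thus $\rho_z(\Gamma)$ is dense in $\SL_2(\C)$.

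Let $U\subset\Omega$ be a disc around $z$. By the theorems of Montel and Hurwitz, a sequence of trace functions which tends to $2$ at $z$ tends to $2$ throughout $U$. Let $z'\in U$, suppose that $g_n(z)\to1$, and let $X_n$ be the traceless part of $g_n(z')$. Then $\tr g_n(z')\to2$, and for every $\gamma\in\Gamma$,
\[
\det\big(X_n\gamma(z')-\gamma(z')X_n\big)=2-\tr[g_n,\gamma](z')\longrightarrow0.
\]
If $X_n$ did not tend to $0$, a limit $X$ of a subsequence of $X_n/\|X_n\|$ would satisfy $\det(X\gamma-\gamma X)=0$ for all $\gamma\in\rho_{z'}(\Gamma)$, and hence for all $\gamma\in\SL_2(\C)$. This is impossible for a nonscalar $X$. So $g_n(z')\to1$.

It follows that $\rho_{z'}\circ\rho_z^{-1}$ extends to a nontrivial continuous endomorphism of $\SL_2(\C)$. Such a map is inner, up to complex conjugation. Hence $\tau(z')\in\{\tau(z),\overline{\tau(z)}\}$ for all $z'\in U$. This is absurd, and the claim is proved.

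Finally, $Z$ is connected, so there is a point $y\in\partial\Omega\subset\Bif$. It is a limit of points $z\in\Omega$ with $\tau(z)^2\notin\R$. By J{\o}rgensen's theorem \cite{Jorgensen}, a pointwise limit of faithful representations onto non-elementary discrete subgroups of $\PSL_2(\C)$ is faithful with discrete image. This gives the assertion for $\rho_y$.
\end{proof}

\section{Large Schottky sets}\label{schottky}

Here we show that a finite subset of $\Gamma$ can be turned into a family of pairwise separated matrices, with a loss that is polynomial in the logarithm of its norm. For discrete groups this is a familiar idea (cf.\ \cite{BJ}). When $\Bif=Z$ we use the valuations at the ends of $Z$ instead, as in \cite{CS}.

\subsection{Notation}
We treat two situations together. In each, $\Gamma$ is embedded in $\SL_2(k)$, and we are given valued extension fields $k_1,\dots,k_M$ of $k$, called \emph{places}.
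\begin{enumerate}
\item[(a)] $M=1$, $k=k_1=\C$, and the image of $\Gamma$ is discrete.
\item[(b)] $k=K$, $E=\{e_1,\dots,e_M\}$, and $k_j$ is the field of meromorphic germs at $e_j$, with $|f|_j=\exp(-\operatorname{ord}_{e_j}f)$.
\end{enumerate}
In both situations $\Gamma$ is unbounded at every place. Put
\[
X_C=\{h\in\Gamma:\|h\|_j\le C\text{ for all }j\}.
\]
The following lemma is unaffected by a change of basis at each place.

\begin{lemma}\label{finite}
For each $C>0$ and each $\xi\in k_1$, the function $h\mapsto|\det(\hat\xi,h\hat\xi)|_1$ takes finitely many values on $X_C$.
\end{lemma}

\begin{proof}
In (a), the set $X_C$ is finite. In (b), the entries of its elements are regular on $Z$ and have poles of bounded order on $E$. So $X_C$ lies in a finite dimensional complex vector space. The map $h\mapsto\det(\hat\xi,h\hat\xi)$ is $\C$-linear, and only finitely many orders of vanishing occur in a finite dimensional space of germs.
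\end{proof}

\subsection{The construction}

\begin{proposition}\label{separate}
In either situation there are $a\in\Gamma$, a finite set $\Phi\subset\Gamma$, a constant $C_0$, and a basis of each $k_j^2$, with the following properties.
\begin{enumerate}
\item At each place, $a=\operatorname{diag}(\alpha,\alpha^{-1})$ with $|\alpha|>1$.
\item Let $t\ge1$, and let $B\subset X_{\exp(t)}$ be finite. Then there is $S\subset\Phi B\Phi$ with $\#S\ge\#B/(C_0t^M)$, such that every element of $S$ is contracting at every place, and any two distinct elements of $S$ are separated at some place.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $F$ as in Lemma \ref{position}, with $\#F>3M$. Given one linear form at each place, some $f\in F$ satisfies the inequality of that lemma for all of them.

\smallskip
\noindent\emph{Step 1: The element $a$.}
For $g,h\in\Gamma$, a suitable entry of $gfh$ is a linear form in $f$ of norm $\|g\|_j\|h\|_j$. So there is $f\in F$ with $\|gfh\|_j\ge c\|g\|_j\|h\|_j$ for all $j$. Matrices of determinant $1$ have norm at least $1/2$. Combining elements that are large at the individual places, we therefore obtain $g\in\Gamma$ of arbitrarily large norm at all places at once. Applying the lemma to $f\mapsto\tr(gf)$ gives $a\in\Gamma$ with $|\tr a|_j>2$ for all $j$. Its eigenvalues lie in $k_j$; in (b) this is because $(\tr a)^2-4$ has a pole of even order. We use an eigenbasis of $a$ at each place, ordered so that (1) holds.

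\smallskip
\noindent\emph{Step 2: Regular elements.}
Given $g$, choose $f'\in F$ so that the first column of $gf'$ has norm comparable to $\|g\|$ at every place. Then choose $f\in F$ so that $|(fgf')_{11}|$ is comparable to that norm. We see that there is a constant $c\in(0,1)$ such that every set $FgF$ contains a \emph{regular} element, meaning an element $g$ with $|g_{11}|\ge c\|g\|$ at every place.

If $g$ is regular, then $|p(g)|,|q(g)|\le1/c$ and $|r(g)|\le4/c^2$. Let $g,g'$ be regular, and write $p,q,r$ and $p',q',r'$ for their coordinates. By \eqref{form},
\[
g^{-1}g'=\begin{pmatrix}1&-q\\0&1\end{pmatrix}
\begin{pmatrix}g'_{11}/g_{11}&0\\(p'-p)g_{11}g'_{11}&g_{11}/g'_{11}\end{pmatrix}
\begin{pmatrix}1&q'\\0&1\end{pmatrix}.
\]
Call $g,g'$ \emph{comparable} if $\frac12\le|g_{11}/g'_{11}|\le2$ at every place. The formula gives a constant $C$ such that, for comparable $g,g'$,
\begin{equation}\label{bounded}
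|p-p'|\le2(|r|+|r'|)\text{ at every place}\quad\Longrightarrow\quad g^{-1}g'\in X_C.
\end{equation}

\smallskip
\noindent\emph{Step 3: A point moved by $X_C$.}
We find $\gamma\in\Gamma$ such that $\xi=\gamma(0)$ satisfies $|\xi|\le c/2$ at every place, and such that no $h\in X_C\setminus\{\pm1\}$ fixes $\xi$ at the first place.

For $h\in X_C$, the quadratic polynomial $\det(\hat x,h\hat x)$ has bounded coefficients. By Lemma \ref{finite}, every $x\in k_1$ therefore has a neighborhood $O(x)$ such that an element of $X_C$ which fixes a point of $O(x)$ also fixes $x$.

Choose $f\in\Gamma$ with $f(0)\neq0,\infty$ at every place. Put
\[
\xi_1=a^{m_1}f(0),\qquad \gamma=a^{m_1}fa^{m_2}f,\qquad \xi=\gamma(0).
\]
Take $m_1$ so large that $|\xi_1|<c/2$ at every place and $\xi_1\in O(0)$. As $m_2\to\infty$, the point $\xi$ tends to $\xi_1$ at every place and is different from it. So for large $m_2$ we have $|\xi|\le c/2$ at every place, and $\xi\in O(\xi_1)\setminus\{0,\xi_1\}$. An element of $X_C$ which fixes $\xi$ at the first place then fixes $\xi_1$, and hence $0$. Having three fixed points, it equals $\pm1$.

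\smallskip
\noindent\emph{Step 4: Separation.}
For regular $g$ put $s_g=a^mg\gamma a^m$. At every place $|1+q\xi|\in[\frac12,\frac32]$, and
\[
p(g\gamma)=g(\xi),\qquad
q(g\gamma)=\frac{\gamma_{12}+q\gamma_{22}}{\gamma_{11}(1+q\xi)},\qquad
r(g\gamma)=\frac{r\cdot r(\gamma)}{(1+q\xi)^2},\qquad
|g(\xi)-p|\le|r|.
\]
These quantities are bounded independently of $g$. By \eqref{scaling}, all the $s_g$ are contracting at every place once $m$ is large.

Suppose that $g,g'$ are comparable and that $s_g,s_{g'}$ are separated at no place. Then \eqref{scaling} gives
\[
|g(\xi)-g'(\xi)|\le\epsilon_m(|r|+|r'|)
\]
at every place, where $\epsilon_m\to0$ is independent of $g,g'$. If $\epsilon_m\le1$, then \eqref{bounded} shows that $h=g^{-1}g'$ lies in $X_C$. Moreover,
\[
|\det(\hat\xi,h\hat\xi)|=|\det(g\hat\xi,g'\hat\xi)|
=\big|g_{11}g'_{11}(1+q\xi)(1+q'\xi)\big|\cdot|g(\xi)-g'(\xi)|\le9\epsilon_m .
\]
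By Lemma \ref{finite}, we may fix $m$ so large that this forces $h$ to fix $\xi$ at the first place. Then $g'=\pm g$ by Step 3.

\smallskip
\noindent\emph{Step 5: Counting.}
The set $FBF$ contains at least $\#B/(\#F)^2$ regular elements. On these, the vector $(\lfloor\log_2|g_{11}|_j\rfloor)_j$ takes $O(t^M)$ values. Keep a largest level set, and keep only one element from each pair $\pm g$. The corresponding elements $s_g$ form the required set $S$, with $\Phi=a^mF\cup F\gamma a^m$.
\end{proof}

\subsection{Passing to discs in $Z$}

\begin{definition}\label{datum}
A \emph{Schottky datum} consists of $a\in\Gamma$, a nonempty finite set $S\subset\Gamma$, disjoint closed coordinate discs $W_1,\dots,W_M\subset Z$, and a holomorphic frame of $\C^2$ near each $W_j$, such that in these frames:
\begin{enumerate}
\item the interior of each $W_j$ meets $\Bif$;
\item $a=\operatorname{diag}(\alpha,\alpha^{-1})$ with $|\alpha|>1$ on $W=\bigcup W_j$;
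\item every element of $S$ is contracting at every point of $W$;
\item any two distinct elements of $S$ are separated at every point of some $W_j$.
\end{enumerate}
\end{definition}

\begin{corollary}\label{exist}
There are a finite set $\Phi\subset\Gamma$ and an integer $M$ with the following property. For every nonempty finite $\Sigma\subset\Gamma$ there is $C$ such that, for all $n\ge1$, there is a Schottky datum with $S\subset\Phi\Sigma^n\Phi$ and $\#S\ge\#\Sigma^n/(Cn^M)$.
\end{corollary}

\begin{proof}
We apply Proposition \ref{separate} to $B=\Sigma^n$, with $t=O(n)$.

If $\Bif\neq Z$, use situation (a) for the embedding $\rho_y$ of Proposition \ref{dichotomy}. The eigenbasis of $a(y)$ extends holomorphically. Contraction and separation are open conditions, so a small disc $W_1$ around $y$ will do.

If $\Bif=Z$, use situation (b). The basis at the place $j$ is a holomorphic frame on a punctured neighborhood of $e_j$. A germ has absolute value less than $1$ exactly when it vanishes at $e_j$. Thus $\alpha^{-1}$ and the germs $p(s),q(s),r(s)$, for $s\in S$, vanish at $e_j$. If $s,s'$ are separated at this place, then so do $r(s)/(p(s)-p(s'))$ and $r(s')/(p(s)-p(s'))$. Any small disc $W_j\subset Z$ close enough to $e_j$ will do.
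\end{proof}

\section{Markers}\label{markers}

Fix a Schottky datum and an integer $J\ge1$. In this section we construct $JM$ elements of $\Gamma$, and as many small discs, so that each element fails to be contracting on just one of the discs. The first step is a variant of the standard way to produce relations near a point where an element changes type \cite{Sullivan,DD}.

Let $I=\{1,\dots,J\}\times\{1,\dots,M\}$. Matrix entries are taken in the frames of the datum, and are holomorphic functions near $W$.

\begin{lemma}\label{zeros}
For $i=(k,j)\in I$ there are $h_i\in\Gamma$ and interior points $z_i$ of $W_j$ such that each $(h_i)_{11}$ has finitely many zeros in $W$, and $(h_i)_{11}(z_l)=0$ if and only if $l=i$.
\end{lemma}

\begin{proof}
Choose $F$ as in Lemma \ref{position} for the field $K$, with $\#F>3(JM+M+2)$. Any four elements of $F$ are linearly independent at every point of a cofinite set $Z^\circ\subset Z$. At such a point, a nonzero linear form vanishes on at most three elements of $F$. Fix points $w_j\in W_j\cap Z^\circ$.

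We construct the pairs $(h_i,z_i)$ one at a time, requiring also that $z_i\in Z^\circ$ and that $(h_i)_{11}$ vanish at none of $w_1,\dots,w_M$. The last condition ensures that it has finitely many zeros in $W$. At the stage $i=(k,j)$, let $P$ consist of $w_1,\dots,w_M$ and the points $z_l$ already chosen.

By Definition \ref{datum}(1) and the open mapping theorem, there is $g\in\Gamma$ with nonconstant trace such that $\tr g(z)\in(-2,2)$ for infinitely many interior points $z$ of $W_j$. Among them choose $z'\in Z^\circ$ at which $d(\tr g)\neq0$ and no earlier function $(h_l)_{11}$ vanishes. Near $z'$ we can write
\[
g=e^{u}\pi_++e^{-u}\pi_-,
\]
where $\pi_\pm$ are holomorphic projectors and $u$ is a local coordinate whose value $u_0$ at $z'$ is purely imaginary.

Choose $f'\in F$ such that the first columns of $\pi_+f'$ and $\pi_-f'$ are nonzero at $z'$. For each $n\ge1$, choose $f\in F$ such that
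\[
A_\pm=(f\pi_\pm f')_{11}\ \text{ are nonzero at }z',\qquad (fg^nf')_{11}\ \text{ is nonzero on }P.
\]
This asks that at most $JM+M+2$ nonzero linear forms in $f$ do not vanish, so it is possible. The same $f$ works for infinitely many $n$, and we consider only those $n$. Near $z'$,
\[
(fg^nf')_{11}=e^{nu}A_++e^{-nu}A_-.
\]

Take a closed disc $|u-u_0|\le\epsilon$ in $Z^\circ$ and in the interior of $W_j$, on which $A_+$, $A_-$ and the earlier $(h_l)_{11}$ have no zeros. Let $\psi$ be a holomorphic logarithm of $-A_-/A_+$ on it. Choose $\nu_n\in2\pi\sqrt{-1}\,\Z$ with $|2nu_0-\nu_n|\le\pi$. Then
\[
2nu-\psi-\nu_n=2n(u-u_0)+O(1).
\]
By Rouch\'e's theorem this function has a zero $z_i$ in the disc when $n$ is large. At that point $(fg^nf')_{11}=0$. We take $h_i=fg^nf'$.
\end{proof}

\begin{proposition}\label{marker}
For $i=(k,j)\in I$ there are $H_i\in\Gamma$ and closed discs $V_i\subset W_j$ such that
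\begin{enumerate}
\item $H_i$ is contracting on $\partial V_i$, and $(H_i)_{11}$ has a zero inside $V_i$;
\item $H_i$ is contracting on $V_l$ for all $l\neq i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V_i$ around $z_i$ so small that $z_i$ is the only zero of $(h_i)_{11}$ in $V_i$, and that no other $(h_l)_{11}$ vanishes on $V_i$. Put $H_i=a^mh_ia^m$. Then $(H_i)_{11}=\alpha^{2m}(h_i)_{11}$. By \eqref{scaling} and compactness, both assertions hold for large $m$.
\end{proof}

\section{Recovering a word from its trace}\label{decoding}

Here we complete the proof of Theorem \ref{technical}. The main point is Proposition \ref{injective}.

\subsection{Notation}
Keep the Schottky datum and the markers of Section \ref{markers}. Put
\[
\kappa=\tfrac12\min\{|r(s)(z)|: s\in S,\ z\in W\}>0,
\]
and choose an integer $D$ with $2^{-D}<\kappa$. It matters that $D$ does not depend on $J$.

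Fix $s_0\in S$. For a tuple $\mathbf w=(w_1,\dots,w_J)$ of words of length $n$ in the alphabet $S$, define
\begin{equation}\label{code}
v(\mathbf w)=s_0^{Dn}\cdot\big(H_{(1,1)}\cdots H_{(1,M)}\,w_1\big)\cdots\big(H_{(J,1)}\cdots H_{(J,M)}\,w_J\big)\in\Gamma.
\end{equation}
The \emph{factors} of $v(\mathbf w)$ are the markers and the individual letters in this expression.

\subsection{Zeros of the trace}

\begin{lemma}\label{haszero}
For every $\mathbf w$ and every $i\in I$, the function $\tr v(\mathbf w)$ has a zero in $V_i$.
\end{lemma}

\begin{proof}
Write $v=v(\mathbf w)=t_1\cdots t_N$ as the product of its factors. All of them are contracting on $\partial V_i$. By \eqref{form} and Lemma \ref{estimates}(3), on $\partial V_i$ we have
\[
\tr v=\prod_\nu(t_\nu)_{11}\cdot\prod_\nu\big(1+q(t_\nu)x_\nu\big)\cdot\big(1+p(v)q(v)+r(v)\big).
\]
Here $|q(t_\nu)x_\nu|<1$ and $|p(v)q(v)+r(v)|\le\frac34$. So $\tr v$ has the same winding number on $\partial V_i$ as $\prod_\nu(t_\nu)_{11}$. The latter function is holomorphic on $V_i$, and it has a zero there because $H_i$ is a factor. The argument principle gives the result.
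\end{proof}

\begin{proposition}\label{injective}
For all large $n$, the map $\mathbf w\mapsto\tr v(\mathbf w)$ is injective.
\end{proposition}

\begin{proof}
In this proof, constants may depend on the datum and the markers, but not on $n$ or on the words. Suppose that $\mathbf w\neq\mathbf w'$ give the same trace. Let $k$ be the first index with $w_k\neq w'_k$, and let $s\neq s'$ be the first letters at which $w_k$ and $w_k'$ differ. Choose $j$ such that $s,s'$ are separated on $W_j$. Put $i=(k,j)$ and $H=H_i$.

By Lemma \ref{haszero}, the common trace function vanishes at some $z\in V_i$. We evaluate all matrices at this point, where every factor other than $H$ is contracting. Cutting \eqref{code} at $H$, write
\[
v(\mathbf w)=PHQ,\qquad v(\mathbf w')=PHQ'.
\]
The common part $P$ has at least $Dn$ factors. Put $Y=QP$ and $Y'=Q'P$, with coordinates $p,q,r$ and $p',q',r'$. Then $\tr(HY)=\tr(HY')=0$.

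We first bound $|p-p'|$ from above. Since $q=P^T(Q^T(0))$ and $q'=P^T(Q'^T(0))$, Lemma \ref{estimates} gives
\[
|q-q'|,\ |r|,\ |r'|\le2^{-Dn},\qquad |p|,\ |p'|,\ |q|,\ |q'|\le\tfrac12 .
\]
By \eqref{form}, the equation $\tr(HY)=0$ reads
\[
(1,q)\,H\,\hat p=-H_{22}\,r,
\]
and similarly for $Y'$. Hence the row vector $\lambda=(1,q)H$ satisfies $\lambda\hat p=O(2^{-Dn})$ and $\lambda\widehat{p'}=O(2^{-Dn})$. Its norm is bounded below, because $\lambda H^{-1}=(1,q)$. From the identities
\[
(p'-p)\lambda_1=p'\,\lambda\hat p-p\,\lambda\widehat{p'},\qquad (p'-p)\lambda_2=\lambda\widehat{p'}-\lambda\hat p,
\]
we conclude that
\begin{equation}\label{upper}
|p-p'|\le C_1\,2^{-Dn}.
\end{equation}

We now bound it from below. Let $Q_0$ be the common initial part of $Q$ and $Q'$ before the letters $s$ and $s'$. It consists of fewer than $M$ markers and at most $n-1$ letters of $S$. We have $p=Q_0(s(x))$ and $p'=Q_0(s'(x'))$ for some $x,x'\in\D$. Parts (1) and (2) of Lemma \ref{estimates} give
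\begin{equation}\label{lower}
|p-p'|\ge c_1\kappa^n
\end{equation}
with $c_1>0$. As $2^{-D}<\kappa$, the bounds \eqref{upper} and \eqref{lower} are incompatible for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{technical}}

\begin{proof}
Consider a Schottky datum with $S\subset B(\ell')$, where $\ell'>0$, and fix $J$. The elements \eqref{code} have length at most $(J+D)n\ell'+O(1)$ as $n\to\infty$. By Proposition \ref{injective} they have $(\#S)^{Jn}$ distinct traces in $K$, and hence in $\C$. Therefore
\[
\liminf_{R\to\infty}\frac1R\log\#\tr B(R)\ge\frac{J}{J+D}\cdot\frac{\log\#S}{\ell'}.
\]
Letting $J\to\infty$ removes the factor $J/(J+D)$.

Now take the data of Corollary \ref{exist}, built from $\Sigma^m$. For these, $\ell'=m\ell+O(1)$ and $\log\#S\ge m\,h(\Sigma)-o(m)$. Letting $m\to\infty$ proves the theorem.
\end{proof}

\section{Applications}\label{applications}

Here we prove Theorems \ref{kleinian}, \ref{main} and \ref{word}, and give the application to braids.

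\subsection{Application One: Kleinian groups and hyperbolic surfaces}

\begin{proof}[Proof of Theorem \ref{kleinian}]
Let $\Gamma\subset\SL_2(\C)$ be the inverse image of $G$. It satisfies the hypotheses of Theorem \ref{technical}. Let $o\in\mathbb H^3$ be the point fixed by $\operatorname{SU}(2)$, and put $|g|=d(o,go)$. This is a length function, the operator norm of $g$ is $e^{|g|/2}$, and by definition $\delta=\limsup_t\frac1t\log\#B(t)$.

Apply Proposition \ref{separate}, in situation (a) for the given embedding of $\Gamma$, to the ball $B(t)$. We obtain a set $S_t\subset B(t+C)$ of pairwise separated matrices with $\#S_t\ge\#B(t)/(Ct)$, where $C$ does not depend on $t\ge1$. By Lemma \ref{estimates}, distinct words of the same length in $S_t$ take different values at $0$. So $h(S_t)=\log\#S_t$. Theorem \ref{technical} with $\Sigma=S_t$ now gives
\[
\liminf_{R\to\infty}\frac1R\log\#\tr B(R)\ \ge\ \limsup_{t\to\infty}\frac{\log\#S_t}{t+C}\ \ge\ \delta .
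\]

An element of $B(R)$ has translation length at most $R$, and the complex length of a loxodromic element determines its trace up to sign. The other elements have only finitely many traces, since their traces are $\pm2$ unless they have finite order, and the finite orders are bounded by Selberg's lemma. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{algebraic}]
A Fuchsian group of finite covolume is finitely generated, has $\delta=1$, and has only real complex lengths. So Theorem \ref{kleinian} gives the lower bound for $D_X(L)$. The upper bound is $D_X(L)\le N_X(L)$. The statement about traces follows because a hyperbolic element of translation length $L$ has trace $\pm2\cosh(L/2)$.

The first assertion of the corollary is immediate. A finitely generated irreducible subgroup of $\SL_2(\C)$ is determined up to conjugacy by the traces of finitely many words in its generators. So only countably many $X$ have all traces algebraic.
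\end{proof}

\subsection{Application Two: Word growth}

\begin{proof}[Proof of Theorem \ref{word}]
Apply Theorem \ref{technical} with $\Sigma=B(1)$ and $\ell=1$. The number of conjugacy classes meeting $B(n)$ lies between $\#\tr B(n)$ and $\#B(n)$.
\end{proof}

\begin{remark}
Neither hypothesis can be omitted. In $\SL_2(\Z)$ with the generators $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, the ball $B(n)$ has at least $2^n$ elements, but their traces are integers of absolute value at most $2\big(\frac{1+\sqrt5}{2}\big)^n$. For transcendental $t$, the solvable group generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(t,t^{-1})$ has exponential growth, but only $n+1$ traces occur in $B(n)$.
\end{remark}

\subsection{Application Three: Closed $3$-braids}
Let $b_n$ be the number of elements of the braid group $B_3$ of length at most $n$ in the Artin generators. Let $j_n$ be the number of distinct Jones polynomials of their closures.

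\begin{proposition}\label{braids}
We have $\lim\frac1n\log j_n=\lim\frac1n\log b_n$.
\end{proposition}

\begin{proof}
Let $\psi$ be the reduced Burau representation at a transcendental number $t$. It is faithful \cite{MP}, and $\det\psi(\beta)=(-t)^{e(\beta)}$, where $e$ is the exponent sum. By Jones \cite{Jones}, the Jones polynomial of the closure of $\beta$ is
\[
(-\sqrt t)^{e(\beta)}\big(t+t^{-1}+\tr\psi(\beta)\big).
\]
Choose $u$ with $u^2=-t$, and put $\psi_0=u^{-e}\psi:B_3\to\SL_2(\C)$. The map $(\psi_0,e)$ is injective, so the image of $\psi_0$ is not virtually solvable. A generator has the transcendental trace $u+u^{-1}$. On the ball of radius $n$, the function $e$ takes at most $2n+1$ values, and $e$ together with the Jones polynomial determines $\tr\psi_0$. Now apply Theorem \ref{word} to $\psi_0(B_3)$.
\end{proof}

\section{History and open questions}\label{history}

\subsection{Multiplicities in the length spectrum}
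Trace identities found by Horowitz \cite{Horowitz} produce many geodesics of equal length. Randol \cite{Randol} deduced that multiplicities are unbounded on every closed hyperbolic surface. On arithmetic surfaces even the mean multiplicity grows exponentially, since the trace set has bounded clustering \cite{LS}. This feature is central to arithmetic quantum chaos \cite{Sarnak}.

Exponential growth of the mean multiplicity does not characterize arithmetic surfaces. Bogomolny and Schmit \cite{BS} gave numerical and heuristic evidence for it in non-arithmetic Hecke triangle groups. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} proved it for semi-arithmetic surfaces of arithmetic dimension two that admit a modular embedding. In all of these examples the traces are algebraic, and Corollary \ref{algebraic} shows that this is unavoidable.

For surfaces with cusps, Sarnak's conjecture was proved by Geninska and Leuzinger \cite{GL}, and Schmutz's conjecture by Hao \cite{Hao}. These results exclude bounded clustering or linear growth for non-arithmetic surfaces, and do not determine the growth exponent. For closed surfaces, Theorem \ref{main} replaces the set of positive volume in Hao's estimate by the complement of a countable set. It does so for all $\epsilon$ at once and in every genus.

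\subsection{Questions}
Our argument counts distinct lengths by exhibiting special geodesics. It gives no bound for the multiplicity of a given length.

\begin{question}
On a very general hyperbolic surface, is the multiplicity of every length $L$ at most $e^{o(L)}$?
\end{question}

When all traces are algebraic, the curve $Z$ is replaced by a finite set of Galois conjugates, and there are no zeros of the trace to read.

\begin{question}
Fix a genus and $\epsilon>0$. Are there only finitely many closed hyperbolic surfaces of that genus with $\liminf_L\frac1L\log D_X(L)\le1-\epsilon$?
\end{question}

\begin{question}
Does Theorem \ref{word} hold, with characteristic polynomials in place of traces, for Zariski dense subgroups of $\SL_d(\C)$ that have a transcendental trace?
\end{question}

\end{document}
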